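\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{\mathsf{Prob}}
\DeclareMathOperator{\inv}{inv}
\newcommand{\la}{\lambda}
\newcommand{\HT}{\mathfrak{h}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title{Stochastic six vertex model and Macdonald processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

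\begin{abstract}
An identity of Borodin relates the height function of the stochastic higher spin six vertex model at one point to a Macdonald measure. Its known many-point extensions require $q=0$. We prove two extensions for general $(q,t)$. The first is an exact identity in law along a vertical line, and it contains Borodin's identity in full generality. The second couples the six vertex height function along any down-right path with the lengths of the partitions of a Macdonald process, with mean error bounded in terms of $q$ and $t$ only. It implies Airy$_2$ asymptotics for homogeneous Macdonald processes with any $(q,t)\in[0,1)^2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Macdonald processes \cite{BC} and stochastic higher spin six vertex models \cite{BP} are two large families of exactly solvable probabilistic systems. Borodin \cite[Theorem 4.2]{B} linked them by equating certain moments of the height function at one point with averages over a Macdonald measure with parameters $(q,t)$. He deduced that the height function and the length $\ell(\la)$ of the random partition have the same one-point asymptotics. His proof compares two contour integrals. He asked for a more conceptual argument, and for an extension to many points.

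Such extensions are known in the Hall--Littlewood case $q=0$. Borodin, Bufetov and Wheeler \cite{BBW} matched the height function along a down-right path with the lengths in a Hall--Littlewood process. Bufetov and Matveev \cite{BM} extended this to the whole quadrant, and Borodin and Wheeler \cite[Theorem 1.6.2]{BW} found a version for nonsymmetric Hall--Littlewood polynomials. We know of no many-point result for general $(q,t)$. The one-point identity rests on the fact that certain Macdonald averages do not depend on $q$, cf.\ \cite{W}, and the multilevel averages of \cite{BCGS} do depend on it.

In this paper we remove the restriction $q=0$ in two ways. Let $\dd(m,n)$ be the number of paths of the vertex model that leave the rectangle $[1,m]\times[1,n]$ through its top side.

The first result, Theorem \ref{th:match}, holds for all the models of \cite[Theorem 4.2]{B}. We arrange the parts of the Macdonald-random partition into a word $w=(w_1,\dots,w_N)$, using the ASEP polynomials of \cite{CGW} as weights, and erase some nonzero letters by an explicit random rule. The positions of the remaining nonzero letters have exactly the law of the jumps of $n\mapsto\dd(M,n)$. In particular, there is a coupling in which
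$$
0\le \#\{i\le n: w_i>0\}-\dd(M,n)\le\chi\qquad\text{for all } n\le N,
$$
where $\chi$ is independent of $w$ and $\Prob\{\chi=k\}=q^k(q;t)_\infty/(t;t)_k$. This bound is optimal. Borodin's identity follows by looking at $n=N$ only. The proof uses the Yang--Baxter equation and a martingale, and no integral formulas.

The second result, Theorem \ref{th:path}, concerns the usual Macdonald processes and the spin $\frac12$ model. Along any down-right path the two can be coupled so that
$$
\E\bigl|\ell(\la(m,n))-\dd(m,n)\bigr|\le C(q,t)
$$
at every point of the path. The constant is explicit, and it depends neither on the path nor on the inhomogeneities. For $q>0$ the two laws are different, so some error is unavoidable. The theorem comes from a comparison on the whole quadrant, Theorem \ref{th:field}: the lengths lie above a Bernoulli last passage percolation if $q\ge t$, and below it if $q\le t$. The main step is an inequality for finite sums, proved in Section \ref{sc:dom}. For $q\ge t$ we obtain it from a nonnegative flow built out of a unitary representation of quantum $\mathfrak{sl}_2$. The case $q<t$ then follows with the help of the FKG inequality.

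As a consequence, the joint scaling limits of the lengths do not depend on $(q,t)$. This is a many-point form of the first part of \cite[Corollary 5.9]{B}. In Section \ref{sc:airy} we use it to prove convergence to the Airy$_2$ process for every $(q,t)\in[0,1)^2$. Such convergence was known for Schur processes ($q=t$) and for Hall--Littlewood processes, see \cite{D}, \cite{ACH}.

The second result has two limitations. It does not cover dual Macdonald variables (vertex models with a negative spin parameter), for which we only have the first result. It also says nothing about the columns of the Young diagrams beyond the first one.

\section{The vertex model in a quadrant}\label{sc:6v}

We use the model of \cite[Section 2]{B}, in different variables. Fix $t\in(0,1)$ and $q\in[0,1)$.

An up-right path enters each row of $\Z_{\ge1}^2$ from the left, no paths enter from below, and a horizontal edge carries at most one path. Row $n$ has a parameter $x_n>0$, and column $m$ has two parameters $(a_m,b_m)$. Suppose that $i$ paths enter the vertex $(m,n)$ from below and $j$ from the left. The numbers $(i',j')$ of paths leaving upwards and to the right are chosen with probabilities
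\begin{equation}\label{eq:weights}
\begin{aligned}
(i,0)\to(i,0):&\quad\frac{t^i-bx}{1-bx},&\qquad (i,0)\to(i-1,1):&\quad\frac{1-t^i}{1-bx},\\
(i,1)\to(i,1):&\quad\frac{1-t^iax}{1-bx},&\qquad (i,1)\to(i+1,0):&\quad\frac{(t^ia-b)x}{1-bx},
\end{aligned}
\end{equation}
where $(x,a,b)=(x_n,a_m,b_m)$. Each column is of one of two types, with an integer $k\ge1$ that may depend on the column:
\begin{itemize}
\item[(i)] $(a_m,b_m)=(y_m,t^ky_m)$, where $y_m>0$ and $x_ny_m<1$ for all $n$;
\item[(ii)] $(a_m,b_m)=(-q^ky_m,-y_m)$, where $y_m>0$.
\end{itemize}
In the notation of \cite{B}, we have $t=Q$, $x_n=u_n^{-1}$, $a_m=s_m/\xi_m$ and $b_m=1/(s_m\xi_m)$, and these two types cover all the matching specifications of \cite[Definition 4.1]{B}. The \emph{spin $\frac12$} model has only columns of type (i) with $k=1$.

Let $\dd(m,n)$ be the number of paths that leave $[1,m]\times[1,n]$ through the top. In terms of the height function $\HT$ of \cite{B}, $\dd(m,n)=n-\HT(m+1,n)$. Fix $M,N\ge1$, and for $\sigma\in\{0,1\}^N$ put
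$$
Z_\sigma(x_1,\dots,x_N)=\Prob\{\dd(M,n)=\sigma_1+\dots+\sigma_n\text{ for all }n\le N\}.
$$
Thus $\sigma_n=0$ means that a path leaves $(M,n)$ to the right. This happens in each of the first $k$ rows if and only if the first $k$ paths do not turn in the first $M$ columns. Hence
\begin{equation}\label{eq:prefix}
\sum_{\sigma:\ \sigma_1=\dots=\sigma_k=0}Z_\sigma=\prod_{n=1}^k\prod_{m=1}^M\frac{1-a_mx_n}{1-b_mx_n},\qquad 0\le k\le N.
\end{equation}

Let $s_i$ exchange $x_i$ and $x_{i+1}$, or the letters $i$ and $i+1$ of a word. The Hecke operators
$$
T_i=t-\frac{x_i-tx_{i+1}}{x_i-x_{i+1}}\,(1-s_i),\qquad 1\le i<N,
$$
act on formal power series in $x_1,\dots,x_N$. Every such series has the form $g_0+g_1x_{i+1}$ with $s_i$-invariant $g_0,g_1$, and
\begin{equation}\label{eq:T}
T_i(g_0+g_1x_{i+1})=tg_0+g_1x_i.
\end{equation}

\begin{definition}
A family of power series $(F_w)$, indexed by words of length $N$ in a totally ordered alphabet, is an \emph{exchange family} if $s_iF_w=F_w$ whenever $w_i=w_{i+1}$, and $T_iF_w=F_{s_iw}$ whenever $w_i<w_{i+1}$.
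\end{definition}

\begin{proposition}\label{pr:YB}
The family $(Z_\sigma)$ is the unique exchange family indexed by $\{0,1\}^N$ that satisfies \eqref{eq:prefix}.
\end{proposition}

\begin{proof}
The exchange relations are a form of the Yang--Baxter equation, cf.\ \cite{BP}. We verify them by induction on $M$, the case $M=0$ being trivial. Fix $i$ and display only the letters $i,i+1$. By \eqref{eq:T}, the relations say that $Z_{00}$ and $Z_{11}$ are $s_i$-invariant, and that $(Z_{01},Z_{10})$ is a combination of $\mathbf p=(1,t)$ and $\mathbf r=(x_{i+1},x_i)$ with $s_i$-invariant coefficients.

Add a column, and fix its incoming and outgoing letters outside the rows $i,i+1$. This fixes the number $j$ of paths that enter row $i$ from below. The weights in the other rows depend on the letters $i,i+1$ only through their sums. Put $u=t^j$, $e_1=x_i+x_{i+1}$ and $e_2=x_ix_{i+1}$. Up to a symmetric denominator, the two vertices in rows $i,i+1$ act as follows, where we list the outputs $\bigl(Z_{00};\,(Z_{01},Z_{10});\,Z_{11}\bigr)$:
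\begin{align*}
00&\mapsto\bigl(1-uae_1+u^2a^2e_2;\ \ (ua-b)(\mathbf r-uae_2\mathbf p);\ \ (ua-b)(tua-b)e_2\bigr),\\
11&\mapsto\bigl((1-u)(1-u/t);\ \ (1-u)(u\mathbf p/t-b\mathbf r);\ \ u^2-ube_1+b^2e_2\bigr),\\
\mathbf p&\mapsto\bigl((1-u)(1+t-uae_1);\ \ u(1-uae_1+abe_2)\mathbf p+(ua-b-tb+tub)\mathbf r;\\
&\qquad\qquad (ua-b)(tue_1-(1+t)be_2)\bigr),\\
\mathbf r&\mapsto\bigl((1-u)(e_1-(1+1/t)uae_2);\\
&\qquad\qquad u(b-ua+(1-u)a/t)e_2\mathbf p+(u-be_1+uabe_2)\mathbf r;\\
&\qquad\qquad (ua-b)e_2((1+t)u-be_1)\bigr).
\end{align*}
All four outputs have the required form.

For uniqueness, take an exchange family for which all the sums in \eqref{eq:prefix} vanish. Suppose that its members with more than $k$ zeros vanish. Then the $k$th sum equals the member indexed by $0^k1^{N-k}$, so this member vanishes. All other members with $k$ zeros are obtained from it by applying $T_i$'s. We conclude by downward induction on $k$.
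\end{proof}

\section{Macdonald measures and processes}\label{sc:mac}

Our references for this section are \cite[Chapter VI]{M} and \cite[Section 2]{BC}. We write $P_\la,Q_\la$ for the Macdonald functions with parameters $(q,t)$, $\la'$ for the conjugate partition, and $(a;t)_n=\prod_{i=0}^{n-1}(1-at^i)$.

The first $M$ columns of the vertex model define a nonnegative specialization $\rho$. A column of type (i) contributes the usual variables $y_m,ty_m,\dots,t^{k-1}y_m$, and a column of type (ii) contributes the dual variables $y_m,qy_m,\dots,q^{k-1}y_m$. The Cauchy identity reads
\begin{equation}\label{eq:cauchy}
\Pi(x;\rho):=\sum_\la P_\la(x_1,\dots,x_N)Q_\la(\rho)=\prod_{n=1}^N\prod_{m=1}^M\frac{(b_mx_n;q)_\infty}{(a_mx_n;q)_\infty}.
\end{equation}
The \emph{Macdonald measure} gives $\la$ the probability $P_\la(x)Q_\la(\rho)/\Pi(x;\rho)$. We need two refinements of it.

The first uses the ASEP polynomials $F_w(x_1,\dots,x_N)$, $w\in\Z_{\ge0}^N$, of Cantini, de Gier and Wheeler \cite{CGW}. We take them from \cite{CMW}, reversing the order of the letters and of the variables. Let $w^+$ be the partition obtained by sorting $w$, and let $0^0=1$.

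\begin{proposition}[{\cite[Section 1]{CMW}}]\label{pr:asep}
The polynomials $F_w$ have nonnegative coefficients and form an exchange family. Moreover, $\sum_{w^+=\la}F_w=P_\la$, and
$$
q^{w_1}F_{w_1,\dots,w_N}(x_1,\dots,x_N)=F_{w_2,\dots,w_N,w_1}(x_2,\dots,x_N,qx_1).
$$
\end{proposition}

Applying the last relation $k$ times and summing over $w$, we get
\begin{equation}\label{eq:shift}
\sum_{w^+=\la}q^{w_1+\dots+w_k}F_w(x)=P_\la(qx_1,\dots,qx_k,x_{k+1},\dots,x_N).
\end{equation}

\begin{definition}
The \emph{Macdonald word} is the random element $w$ of $\Z_{\ge0}^N$ with probabilities $F_w(x)Q_{w^+}(\rho)/\Pi(x;\rho)$. The partition $w^+$ is distributed according to the Macdonald measure.
\end{definition}

The second refinement is the Macdonald process. Here we allow any $(q,t)\in[0,1)^2$, and take positive $x_n,y_m$ with $x_ny_m<1$ for all $m,n$. A \emph{down-right path} is a lattice path in $\Z_{\ge0}^2$ with steps $(1,0)$ and $(0,-1)$ that leads from the vertical axis to the horizontal axis.

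\begin{definition}
The \emph{Macdonald process} on a down-right path $\Gamma$ is a random family of partitions $\la(m,n)$, $(m,n)\in\Gamma$, which are empty on the axes. Its probabilities are proportional to the product of $P_{\la(m,n)/\la(m,n-1)}(x_n)$ over the vertical steps and $Q_{\la(m,n)/\la(m-1,n)}(y_m)$ over the horizontal steps of $\Gamma$. A \emph{Macdonald field} is a random family of partitions indexed by $\Z_{\ge0}^2$ whose restriction to every down-right path is the Macdonald process.
\end{definition}

The law of a single $\la(m,n)$ is the Macdonald measure with variables $x_1,\dots,x_n$ and $y_1,\dots,y_m$. Processes on different paths are related by the skew Cauchy identity
\begin{equation}\label{eq:skew}
\sum_\nu P_{\nu/\mu}(x)Q_{\nu/\la}(y)=\frac{(txy;q)_\infty}{(xy;q)_\infty}\sum_\kappa P_{\la/\kappa}(x)Q_{\mu/\kappa}(y).
\end{equation}
Both sides are nonzero exactly when $|\la'_j-\mu'_j|\le1$ for all $j$. In that case we denote by $\mathbb P^+_{\la,\mu}$ and $\mathbb P^-_{\la,\mu}$ the laws of $\nu$ and $\kappa$ obtained by normalizing the terms of the two sums.

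The weights and the normalizing constants of these laws, and of the Macdonald processes, are continuous in $(q,t)\in[0,1)^2$. By Scheff\'e's lemma, all of them are continuous in $(q,t)$ in total variation.

\section{Matching distributions}\label{sc:match}

In this section we recover the function $n\mapsto\dd(M,n)$ from the Macdonald word. Below $\binom rk_t$ is the Gaussian binomial coefficient, and $\inv(w)=\#\{i<j:w_i>w_j\}$.

For each $j\ge1$ let $\epsilon^{(j)}$ be a random infinite sequence of zeros and ones, generated as follows. If it has produced $n_0$ zeros and $n_1$ ones so far, then its next term is
$$
0\ \text{ with probability }\ \frac{q^jt^{n_1}(1-qt^{n_0})}{1-q^{j+1}t^{n_0+n_1}},\qquad
1\ \text{ with probability }\ \frac{1-q^jt^{n_1}}{1-q^{j+1}t^{n_0+n_1}}.
$$
These are deformed P\'olya urns, cf.\ \cite{GO}. We take them independent of each other and of the Macdonald word. The probability that $\epsilon^{(j)}$ begins with a given word $e$, having $n_0$ zeros and $n_1$ ones, equals
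\begin{equation}\label{eq:urn}
t^{\inv(e)}\,q^{jn_0}\,\frac{(q;t)_{n_0}(q^j;t)_{n_1}}{(q^{j+1};t)_{n_0+n_1}}.
\end{equation}

\begin{definition}
For $w\in\Z_{\ge0}^N$ define words $w^{(0)}=w,w^{(1)},w^{(2)},\dots$ as follows. To get $w^{(j)}$, replace the $r$th occurrence of the letter $j$ in $w^{(j-1)}$, counted from the left, by $0$ if $\epsilon^{(j)}_r=0$, and by $j+1$ otherwise. The \emph{thinning} of $w$ is the word $\sigma\in\{0,1\}^N$ with $\sigma_n=1$ if and only if $w_n^{(j)}>0$ for all $j$.
\end{definition}

Note that $w^{(j)}$ contains none of the letters $1,\dots,j$.

\begin{theorem}\label{th:match}
Take any of the vertex models of Section \ref{sc:6v}, and let $\sigma$ be the thinning of the corresponding Macdonald word $w$. Then
$$
\bigl(\dd(M,n)\bigr)_{1\le n\le N}\ \overset{d}{=}\ (\sigma_1+\dots+\sigma_n)_{1\le n\le N}.
$$
Furthermore, there is a random variable $\chi$, independent of $w$, such that
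$$
0\le\#\{i\le n:w_i>0\}-(\sigma_1+\dots+\sigma_n)\le\chi\quad\text{for all }n\le N,
$$
and $\Prob\{\chi=k\}=q^k(q;t)_\infty/(t;t)_k$ for $k\ge0$.
\end{theorem}

Let $\Lambda(w,\sigma)$ be the probability that the thinning of a fixed word $w$ equals $\sigma$. We need two properties of this kernel.

\begin{lemma}\label{lm:equiv}
If $(H_w)_{w^+=\la}$ is an exchange family, then so is $\bigl(\sum_{w}H_w\Lambda(w,\sigma)\bigr)_\sigma$.
\end{lemma}

\begin{proof}
Two operations preserve exchange families. The first applies a nondecreasing map to the letters, and adds up the members whose indices become equal. If the letters $i,i+1$ of the new word differ, the required relation holds term by term. If they are equal, the sum consists of $s_i$-invariant terms and of pairs $H_w+H_{s_iw}=(1+T_i)H_w$, which are $s_i$-invariant by \eqref{eq:T}.

The second operation splits a letter $c$ into two adjacent letters $c_0<c_1$. A new word is an old word $w$ together with a binary word $e$ that records the subscripts, and we assign to it $H_w\,p(e)$, where $p(e)$ is given by \eqref{eq:urn}. If $w_i=w_{i+1}=c$, then $T_iH_w=tH_w$, while replacing adjacent letters $01$ by $10$ multiplies $p(e)$ by $t$. Otherwise $s_i$ does not change $e$. In both cases the relations hold.

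The passage from $w^{(j-1)}$ to $w^{(j)}$ splits $j$ into $j_0<j_1$ and then sends $j_0\mapsto0$, $j_1\mapsto j+1$. This map is nondecreasing, because the letters $1,\dots,j-1$ are absent. It remains to send all positive letters of $w^{(j)}$ to $1$ and to let $j\to\infty$.
\end{proof}

\begin{lemma}\label{lm:mart}
For $0\le k\le N$ we have $\sum_{\sigma:\ \sigma_1=\dots=\sigma_k=0}\Lambda(w,\sigma)=q^{w_1+\dots+w_k}$.
\end{lemma}

\begin{proof}
Let $n_1$ be the number of ones among the first $r$ terms of $\epsilon^{(j)}$. By \eqref{eq:urn} and the Chu--Vandermonde identity $\sum_n\binom rn_tA^n(A;t)_{r-n}(B;t)_n=(AB;t)_r$,
$$
\E q^{(j+1)n_1}=q^{jr}\sum_{n=0}^r\binom rn_t\,q^n\,\frac{(q;t)_{r-n}(q^j;t)_n}{(q^{j+1};t)_r}=q^{jr}.
$$
Take for $r$ the number of occurrences of $j$ among the first $k$ letters of $w^{(j-1)}$. We see that $q^{w_1^{(j)}+\dots+w_k^{(j)}}$, $j\ge0$, is a bounded martingale. A letter that never becomes $0$ tends to infinity, so the martingale converges to the indicator of $\{\sigma_1=\dots=\sigma_k=0\}$.
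\end{proof}

\begin{proof}[Proof of Theorem \ref{th:match}]
The law of $\sigma$ is
$$
\widetilde Z_\sigma=\Pi(x;\rho)^{-1}\sum_wF_w(x)Q_{w^+}(\rho)\Lambda(w,\sigma).
$$
Since $\Pi$ is symmetric, this is an exchange family by Lemma \ref{lm:equiv}. By Lemma \ref{lm:mart}, \eqref{eq:shift} and \eqref{eq:cauchy},
$$
\sum_{\sigma:\ \sigma_1=\dots=\sigma_k=0}\widetilde Z_\sigma=\frac{\Pi(qx_1,\dots,qx_k,x_{k+1},\dots,x_N;\rho)}{\Pi(x;\rho)}=\prod_{n=1}^k\prod_{m=1}^M\frac{1-a_mx_n}{1-b_mx_n}.
$$
Proposition \ref{pr:YB} gives $\widetilde Z_\sigma=Z_\sigma$ as power series. The sum over $w$ is dominated coefficientwise by \eqref{eq:cauchy}. Hence both sides are analytic, and equal, in the whole allowed range of the $x_n$.

Let $\chi_j$ be the total number of zeros in $\epsilon^{(j)}$, and put $\chi=\sum_j\chi_j$. At most $\chi$ nonzero letters of $w$ are ever replaced by $0$, which gives the inequalities. Summing \eqref{eq:urn} over $e$ and letting $n_1\to\infty$, we find
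$$
\Prob\{\chi_j=k\}=q^{jk}\,\frac{(q;t)_k}{(t;t)_k}\,\frac{(q^j;t)_\infty}{(q^{j+1};t)_\infty},\qquad
\E s^{\chi_j}=\frac{(q^{j+1}s;t)_\infty}{(q^js;t)_\infty}\,\frac{(q^j;t)_\infty}{(q^{j+1};t)_\infty}
$$
for $0\le s<1$. The product over $j$ telescopes to $\E s^\chi=(q;t)_\infty/(qs;t)_\infty$, which is the generating function of the stated law.
\end{proof}

\begin{example}
The bound by $\chi$ cannot be improved. Take $x_n\equiv1$ and a single column, of type (ii) with $k=1$. The letters of $w$ are then independent Bernoulli variables. As $N\to\infty$, every term of every $\epsilon^{(j)}$ is eventually used, so the number of erased letters converges to $\chi$.
\end{example}

\begin{remark}
Let us derive \cite[Theorem 4.2]{B}. Fix $\la$, and give its rearrangements $w$ probabilities proportional to $t^{\inv(w)}$. These constants form an exchange family. By Lemma \ref{lm:equiv}, the law of $\sigma$ given its number $h$ of zeros is proportional to $t^{\inv(\sigma)}$. Averaging Lemma \ref{lm:mart} over $w$ and multiplying by $t^{k(k-1)/2}\binom Nk_t$, we obtain
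$$
\E\,t^{k(k-1)/2}\binom hk_t=e_k(q^{\la_1}t^{N-1},\dots,q^{\la_N}),
$$
where $e_k$ is the elementary symmetric polynomial. The law of $h$ given $w$ depends only on $w^+$. Averaging over the Macdonald measure and using Theorem \ref{th:match} therefore gives
$$
(-1)^k\E\prod_{i=1}^k\frac{t^{\HT(M+1,N)}-t^{i-1}}{1-t^i}=\E e_k(q^{\la_1}t^{N-1},\dots,q^{\la_N}).
$$
\end{remark}

Taking expectations in Theorem \ref{th:match}, we get the estimate needed in Section \ref{sc:coupling}.

\begin{corollary}\label{cr:mean}
For $\la$ distributed according to the Macdonald measure,
$$
0\le\E\ell(\la)-\E\dd(M,N)\le c(q,t),\qquad c(q,t):=\E\chi=\sum_{i\ge0}\frac{qt^i}{1-qt^i}.
$$
\end{corollary}

\section{A stochastic domination}\label{sc:dom}

This section contains the inequality behind the coupling of Section \ref{sc:coupling}. Assume $0<q,t<1$, and put
\begin{equation}\label{eq:f}
f(u)=\frac{(1-u/q)(1-qu/t)}{(1-u)(1-u/t)}=1+\frac{(1-q)(q-t)}{qt}\,\frac{u}{(1-u)(1-u/t)}.
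\end{equation}
Observe that $f(t/u)=f(u)$.

\begin{definition}
A finite or infinite sequence $v_1>v_2>\dots$ of positive numbers is \emph{spaced} if every ratio $v_{j+1}/v_j$ either equals $q$ or is at most $qt$. A set $I$ of indices is \emph{admissible} if $j+1\in I$ and $v_{j+1}=qv_j$ together imply $j\in I$. Its weight is
$$
W(I)=\prod_{i\in I,\ j\notin I}f(v_i/v_j).
$$
\end{definition}

If $I$ is admissible, $i\in I$ and $j\notin I$, then
\begin{equation}\label{eq:gaps}
\text{either}\quad i<j\ \text{ and }\ v_j/v_i\le q^{j-i},\qquad\text{or}\quad i>j\ \text{ and }\ v_i/v_j\le tq^{i-j}.
\end{equation}
Hence each factor of $W(I)$ equals $f(u)$ for some $0<u\le tq^{|i-j|}$. By \eqref{eq:f} the factors are positive. They are at least $1$ if $q\ge t$, and at most $1$ if $q\le t$.

\begin{proposition}\label{pr:dom}
Let $v_1,\dots,v_n$ be spaced and $0<z<1$. For every function $H$ on admissible sets that is nondecreasing under inclusion,
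\begin{equation}\label{eq:dom}
\sum_Iz^{|I|}W(I)H(I)\le\sum_Iz^{n-|I|}W(I)H(I).
\end{equation}
In particular, the two sums are equal when $H$ is constant.
\end{proposition}

The equality for constant $H$ is a case of an identity of Ruijsenaars \cite{R}.

The proof needs some notation. Put $[k]=(q^{k/2}-q^{-k/2})/(q^{1/2}-q^{-1/2})$, and let $[k]!$ and $\qb mk$ be the corresponding factorials and binomial coefficients. Set
$$
\omega(u,v)=\frac{q^{1/2}u-q^{-1/2}v}{u-v}.
$$
If an argument of $\omega$ is a set, we take the product over its elements. Call a pair $(B,A)$ of disjoint finite sets of positive numbers \emph{separated} if $u/v\le q$ for all $u<v$ in $A\cup B$. In that case $\omega(u,v)\ge0$ for all distinct $u,v\in A\cup B$. For a function $g$ of separated pairs, define
\begin{align*}
(\mathcal Lg)(B,A)&=\sum_{u\in B}\omega(B\setminus u,u)\,\omega(u,A)\,g(B\setminus u,A),\\
(\mathcal Rg)(B,A)&=\sum_{u\in A}\omega(B,u)\,\omega(u,A\setminus u)\,g(B,A\setminus u).
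\end{align*}

\begin{lemma}\label{lm:g}
Let $n\ge1$ and $0<z<1$. There is a nonnegative function $g$ on separated pairs of total size $n-1$ such that
$$
(\mathcal Lg-\mathcal Rg)(B,A)=z^{|A|}-z^{|B|}
$$
for all separated pairs of total size $n$.
\end{lemma}

\begin{proof}
Write $\alpha=|A|$ and $\beta=|B|$. Summing the residues of $\omega(B,u)\,\omega(u,A)\,du/u$, including those at $0$ and $\infty$, we get
\begin{equation}\label{eq:res}
(\mathcal L1-\mathcal R1)(B,A)=[\beta-\alpha].
\end{equation}
In particular, $\sum_{u\in C}\omega(C\setminus u,u)=\sum_{u\in C}\omega(u,C\setminus u)=[\,|C|\,]$.

\emph{Step 1: a representation.} Fix the set $S=A\cup B$. Consider the Euclidean space with an orthonormal basis $|B,A\rangle$ indexed by all splittings of $S$, graded by $\alpha$. Define
$$
E|B,A\rangle=\sum_{u\in B}\sqrt{\omega(B\setminus u,u)\,\omega(u,A)}\ |B\setminus u,A\cup u\rangle.
$$
Operators of this kind are standard for quantum groups, cf.\ \cite{GV}. The matrix elements of $E^*E$ and of $EE^*$ between $|B_0\cup u,A_0\cup v\rangle$ and $|B_0\cup v,A_0\cup u\rangle$ both equal the square root of
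$$
\omega(B_0,\{u,v\})\,\omega(\{u,v\},A_0)\,\omega(u,v)\,\omega(v,u).
$$
Together with \eqref{eq:res}, this shows that $E^*E-EE^*$ is diagonal with entries $[\beta-\alpha]$.

Let $K_r$ be the kernel of $E^*$ in degree $r$. Induction on $k$ gives
$$
E^*E^{k+1}=[k+1]\,[\,|S|-2r-k\,]\,E^k\quad\text{on }K_r.
$$
It follows that the space of degree $\alpha$ is the orthogonal sum of the subspaces $E^{\alpha-r}K_r$ with $0\le r\le\min(\alpha,\beta)$. On the $r$th summand we have $E^*E=[\alpha-r+1][\beta-r]$ and $EE^*=[\alpha-r][\beta-r+1]$. Let $\pi_r(B,A)$ be the squared norm of the projection of $|B,A\rangle$ to this summand, and set $\pi_r(B,A)=0$ for $r>\min(\alpha,\beta)$. Then $\pi_r\ge0$ and $\sum_r\pi_r=1$.

For $C\subset B$ with $|C|=s$, the coefficient of $|B\setminus C,A\cup C\rangle$ in $E^s|B,A\rangle$ is
$$
\sqrt{\omega(B\setminus C,C)\,\omega(C,A)}\ \sum\prod_{i<j}\omega(u_j,u_i),
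$$
where the sum is over the orderings $u_1,\dots,u_s$ of $C$. This sum equals $[s]!$ by \eqref{eq:res}. Computing $\|E^s|B,A\rangle\|^2/[s]!^2$ in two ways, we obtain
\begin{equation}\label{eq:Phi}
\Phi_s(B,A):=\sum_{C\subset B,\ |C|=s}\omega(B\setminus C,C)\,\omega(C,A)=\sum_r\qb{\beta-r}{s}\qb{\alpha-r+s}{s}\pi_r(B,A).
\end{equation}

\emph{Step 2: the action of $\mathcal L$ and $\mathcal R$ on $\pi_r$.} Let $\alpha+\beta=n$. We claim that, at the pair $(B,A)$,
\begin{equation}\label{eq:Lpi}
\begin{aligned}
\mathcal L\pi_r&=[n-2r]\,(\pi_0+\dots+\pi_r)&&\text{for }0\le r\le\min(\alpha,\beta-1),\\
\mathcal R\pi_r&=[n-2r]\,(\pi_0+\dots+\pi_r)&&\text{for }0\le r\le\min(\alpha-1,\beta).
\end{aligned}
\end{equation}
For larger $r$ the left-hand sides vanish by definition.

Grouping the terms of $\mathcal L\Phi_s$ by the set $C\cup u$ and using \eqref{eq:res}, we get $\mathcal L\Phi_s=[s+1]\Phi_{s+1}$. Put $r_*=\min(\alpha,\beta-1)$. By \eqref{eq:Phi}, this relation reads
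\begin{equation}\label{eq:lin}
\sum_{r=0}^{r_*}\xi_s(r)\,\mathcal L\pi_r=\sum_{r=0}^{r_*+1}\eta_s(r)\,\pi_r,
\end{equation}
where
$$
\xi_s(r)=\qb{\beta-1-r}{s}\qb{\alpha-r+s}{s},\qquad\eta_s(r)=[s+1]\qb{\beta-r}{s+1}\qb{\alpha-r+s+1}{s+1}.
$$
We have $\eta_s(r_*+1)=0$, and for $r\le r_*$,
$$
\eta_s(r)-\eta_s(r+1)=\xi_s(r)\,\frac{[\beta-r][\alpha-r+s+1]-[\beta-r-s-1][\alpha-r]}{[s+1]}=\xi_s(r)\,[n-2r].
$$
Summation by parts turns the right-hand side of \eqref{eq:lin} into
$$
\sum_{r=0}^{r_*}\xi_s(r)\,[n-2r]\,(\pi_0+\dots+\pi_r).
$$
Since $\xi_s(r)\ne0$ exactly when $r\le\beta-1-s$, the functions $\xi_s$ span all functions on $\{0,\dots,r_*\}$. This proves the first line of \eqref{eq:Lpi}. The second line is proved in the same way, with $E^*$ in place of $E$, with $\sum_{C\subset A,\,|C|=s}\omega(B,C)\,\omega(C,A\setminus C)$ in place of $\Phi_s$, and with $\alpha$ and $\beta$ exchanged.

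\emph{Step 3: the function $g$.} Put
$$
g=\sum_{0\le r<n/2}\frac{z^r-z^{n-r}}{[n-2r]}\,\pi_r\ \ge0.
$$
By \eqref{eq:Lpi}, all terms of $\mathcal Lg-\mathcal Rg$ cancel if $\alpha=\beta$. Otherwise only the term $r=\min(\alpha,\beta)$ remains, and for this $r$ we have $\pi_0+\dots+\pi_r=1$. It comes from $\mathcal Lg$ if $\alpha<\beta$, and from $\mathcal Rg$ if $\alpha>\beta$. In all cases the result is $z^\alpha-z^\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dom}]
\emph{The case $q\ge t$.} Put $\tau=q/t$ and $v_I=\{v_i:i\in I\}$. Directly from \eqref{eq:f}, $f(u/v)=\omega(v,u)/\omega(v,\tau u)$. Hence for an admissible $I$ with complement $J$,
\begin{equation}\label{eq:Womega}
W(I)=\omega(v_J,v_I)/\omega(v_J,\tau v_I).
\end{equation}
By \eqref{eq:gaps}, for $i\in I$ and $j\in J$ we have either $v_j/(\tau v_i)\le t\le q$ or $\tau v_i/v_j\le q^2$. Thus the pair $(v_J,\tau v_I)$ is separated, and every $\omega(v_j,\tau v_i)$ is strictly positive. This is the only place where $q\ge t$ is used.

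Let $g$ be as in Lemma \ref{lm:g}. Suppose that $\{1,\dots,n\}=I\sqcup\{k\}\sqcup K$, with $I$ and $I\cup k$ admissible. Define the flow from $I$ to $I\cup k$ by
$$
\mathcal J(I,k)=\omega(v_K,v_k)\,\omega(v_k,v_I)\,\frac{\omega(v_K,v_I)}{\omega(v_K,\tau v_I)}\,g(v_K,\tau v_I)\ \ge0.
$$
Fix an admissible $I$ with complement $J$. By \eqref{eq:Womega},
\begin{align*}
\mathcal J(I,k)&=W(I)\,\omega(v_{J\setminus k},v_k)\,\omega(v_k,\tau v_I)\,g(v_{J\setminus k},\tau v_I),&&k\in J,\\
\mathcal J(I\setminus k,k)&=W(I)\,\omega(v_J,\tau v_k)\,\omega(\tau v_k,\tau v_{I\setminus k})\,g(v_J,\tau v_{I\setminus k}),&&k\in I.
\end{align*}
The first right-hand side vanishes if $I\cup k$ is not admissible, and the second vanishes if $I\setminus k$ is not admissible, because $\omega(u,qu)=0$. Therefore the flow out of $I$ minus the flow into $I$ equals
$$
W(I)\,(\mathcal Lg-\mathcal Rg)(v_J,\tau v_I)=W(I)\bigl(z^{|I|}-z^{n-|I|}\bigr).
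$$
Multiplying by $H(I)$ and summing over $I$, we find
$$
\sum_I\bigl(z^{n-|I|}-z^{|I|}\bigr)W(I)H(I)=\sum_{I,k}\mathcal J(I,k)\bigl(H(I\cup k)-H(I)\bigr)\ge0.
$$

\emph{The case $q<t$.} We first treat $H\equiv1$. Fix $q$, $z$, the set of $j$ with $v_{j+1}=qv_j$, and the numbers $v_{j+1}/(qtv_j)\in(0,1]$ for all other $j$. The difference of the two sides of \eqref{eq:dom} is then a rational function of $t$. It vanishes for $t\le q$, by the first case applied to $H\equiv\pm1$. So it vanishes identically.

Admissible sets are closed under unions and intersections. All factors of $W$ now lie in $(0,1]$, and the indicator of $\{i\in I,\,j\notin I\}$ is a submodular function of $I$. Hence $W(I\cup I')W(I\cap I')\ge W(I)W(I')$. By the FKG inequality \cite{FKG}, nondecreasing functions are nonnegatively correlated under the probability measure proportional to $z^{|I|}W(I)$. The function $z^{n-2|I|}$ is nondecreasing, and we have just shown that its mean is $1$. Thus $\E\bigl(z^{n-2|I|}H\bigr)\ge\E H$, which is \eqref{eq:dom}.
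\end{proof}

\section{Coupling along down-right paths}\label{sc:coupling}

We now apply Proposition \ref{pr:dom} to the two sides of \eqref{eq:skew}. Fix $\la,\mu$ with $|\la'_j-\mu'_j|\le1$ for all $j$, and put $z=xy\in(0,1)$. Call a column $j$ \emph{free} if $\la'_j=\mu'_j$, and \emph{fixed} otherwise. Let $\mathcal F$ be the set of free columns. For $0<q,t<1$, the sequence $v_j=q^jt^{-\la'_j}$, $j\in\mathcal F$, is spaced.

In a fixed column, the partitions in \eqref{eq:skew} must have $\nu'_j=\max(\la'_j,\mu'_j)$ and $\kappa'_j=\min(\la'_j,\mu'_j)$. We encode $\nu$ by the set $I=\{j\in\mathcal F:\nu'_j=\la'_j+1\}$, and $\kappa$ by the set $I=\{j\in\mathcal F:\kappa'_j=\la'_j\}$. Then the possible $\nu$ correspond to the finite admissible subsets of $\mathcal F$, and the possible $\kappa$ to the cofinite ones.

\begin{lemma}\label{lm:weights}
For $0<q,t<1$, the probability $\mathbb P^+_{\la,\mu}(\nu)$ is proportional to $z^{|I|}W(I)$, and $\mathbb P^-_{\la,\mu}(\kappa)$ is proportional to $z^{|\mathcal F\setminus I|}W(I)$.
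\end{lemma}

\begin{proof}
For any partition $\kappa$ write $v_j(\kappa)=q^jt^{-\kappa'_j}$. If a horizontal strip $\la/\kappa$ occupies the set of columns $K$, then
\begin{equation}\label{eq:pieri}
P_{\la/\kappa}(x)=x^{|K|}\prod_{\substack{i\in K,\ j\notin K\\ j<i}}f\Bigl(\frac{v_i(\kappa)}{v_j(\kappa)}\Bigr),\qquad
Q_{\la/\kappa}(y)=y^{|K|}\prod_{\substack{i\in K,\ j\notin K\\ j>i}}f\Bigl(\frac{v_i(\kappa)}{v_j(\kappa)}\Bigr).
\end{equation}
The first formula is the Pieri coefficient $\psi_{\la/\kappa}(q,t)=\psi'_{\la'/\kappa'}(t,q)$ of \cite[Section VI.6]{M}. For the second, use $Q_{\la/\kappa}=(b_\la/b_\kappa)P_{\la/\kappa}$. Here $b_\la$ is the product of $(1-q^{a}t^{l+1})/(1-q^{a+1}t^{l})$ over the boxes of $\la$, where $a$ and $l$ are the arm and leg lengths. Grouping the boxes of column $i$ by their arm length $j-i$ gives
$$
\frac{b_\la}{b_\kappa}=\prod_{i<j}\frac{\Theta(v_j(\la)/v_i(\la))}{\Theta(v_j(\kappa)/v_i(\kappa))},\qquad
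\Theta(u)=\frac{(u;t)_\infty(tu;t)_\infty}{(qu;t)_\infty(tu/q;t)_\infty}.
$$
Since $\Theta(tu)/\Theta(u)=f(tu)=f(1/u)$, the second formula follows.

Substitute \eqref{eq:pieri} into $P_{\nu/\mu}(x)Q_{\nu/\la}(y)$. The powers of $x$ and $y$ give a constant times $z^{|I|}$. Pairs of free columns give $W(I)$, and pairs of fixed columns give a constant. Let $i$ be free and $k$ fixed. If $\la'_k>\mu'_k$, this pair contributes only when $i<k$. The factor is $f(v_i/v_k(\la))$ if $i\in I$, and $f(v_k(\mu)/v_i)$ if $i\notin I$. If $\la'_k<\mu'_k$, the pair contributes only when $i>k$, and the two factors are $f(v_i/v_k(\mu))$ and $f(v_k(\la)/v_i)$. In both cases the product of the two arguments is $t$, so the factor does not depend on $I$.

In $P_{\la/\kappa}(x)Q_{\mu/\kappa}(y)$, a pair of free columns $i\in I$, $j\notin I$ contributes $f(tv_j/v_i)=f(v_i/v_j)$. A free $i$ and a fixed $k$ contribute under the same conditions as before. The factor is $f(v_k(\kappa)/v_i)$ if $i\in I$, and $f(tv_i/v_k(\kappa))$ if $i\notin I$. These are again equal.
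\end{proof}

\begin{proposition}\label{pr:local}
Let $(q,t)\in[0,1)^2$ and $\ell(\la)=\ell(\mu)=l$. Put
$$
p^+=\mathbb P^+_{\la,\mu}\{\ell(\nu)=l+1\},\qquad p^-=\mathbb P^-_{\la,\mu}\{\ell(\kappa)=l\}.
$$
Then $p^+\ge zp^-$ if $q\ge t$, and $p^+\le zp^-$ if $q\le t$.
\end{proposition}

\begin{proof}
By continuity we may assume $q,t>0$. The first column is free, and both events read $1\in I$.

Consider first a finite spaced sequence $v_1,\dots,v_n$, $n\ge2$, and the measures $z^{|I|}W(I)$ and $z^{n-|I|}W(I)$. They have the same total mass by Proposition \ref{pr:dom}. The admissible sets containing $1$ are the sets $\{1\}\cup I'$, where $I'$ is admissible for $v_2,\dots,v_n$. Their weights are $W'(I')H(I')$, where $W'$ is the weight for the shorter sequence and $H(I')=\prod_{j\ge2,\,j\notin I'}f(v_1/v_j)$. Hence
$$
\sum_{I\ni1}z^{|I|}W(I)-z\sum_{I\ni1}z^{n-|I|}W(I)=z\sum_{I'}\bigl(z^{|I'|}-z^{n-1-|I'|}\bigr)W'(I')H(I').
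$$
The function $H$ is nonincreasing if $q\ge t$, and nondecreasing if $q\le t$. By Proposition \ref{pr:dom}, the right-hand side is nonnegative in the first case and nonpositive in the second. This is the desired inequality for the two finite measures.

Apply it to $\mathcal F\cap[1,L]$ with $L>L_0=\max(\la_1,\mu_1)$; a similar truncation is used in \cite{SV}. An admissible set has the form $I=I_0\cup(L_0,L_0+k]$, where $I_0\subset\mathcal F\cap[1,L_0]$ is admissible and $0\le k\le L-L_0$. Denote its weight by $W_L(I)$, and put $k'=L-L_0-k$. By \eqref{eq:f} and \eqref{eq:gaps}, each factor satisfies $|\log f(v_i/v_j)|\le Cq^{|i-j|}$, so $W_L(I)$ is bounded uniformly in $k$ and $L$.

As $L\to\infty$ with $k$ fixed, $W_L(I)\to W(I)$. With $k'$ fixed, $W_L(I)\to C_{k'}W(I_0\cup(L_0,\infty))$, where $C_{k'}>0$ does not depend on $I_0$. The two measures carry the factors $z^k$ and $z^{k'}$, respectively. By dominated convergence and Lemma \ref{lm:weights}, the two probabilities of $\{1\in I\}$ tend to $p^+$ and $p^-$.
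\end{proof}

Let $\varepsilon_{m,n}$, $m,n\ge1$, be independent Bernoulli variables with means $x_ny_m$. Define $G=0$ on the axes, and
\begin{equation}\label{eq:lpp}
G(m,n)=\max\bigl\{G(m-1,n),\ G(m,n-1),\ G(m-1,n-1)+\varepsilon_{m,n}\bigr\}.
\end{equation}
This is the last passage model studied in \cite{S}. Comparing with \eqref{eq:weights}, we see that $G$ is also the function $\dd$ of the spin $\frac12$ model at $t=0$.

\begin{theorem}\label{th:field}
One can define $G$ and Macdonald fields $\la^{q,t}$ for all $(q,t)\in[0,1)^2$ on one probability space so that the following holds. For each $(q,t)$, almost surely, for all $m,n$,
$$
\ell(\la^{q,t}(m,n))\ge G(m,n)\ \text{ if }q\ge t,\qquad \ell(\la^{q,t}(m,n))\le G(m,n)\ \text{ if }q\le t.
$$
Moreover, $\E|\ell(\la^{q,t}(m,n))-G(m,n)|\le c(\max(q,t),t)$ for all $m,n$.
\end{theorem}

\begin{proof}
We grow the field square by square, as in \cite{BM} and \cite{BMP}, and use Proposition \ref{pr:local} to choose the local rule. Suppose that $q\ge t$. For $q\le t$ one reverses the inequalities in the construction, and for $q=t$ they become equalities.

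Given $\la$ and $\mu$, let $\kappa$ have the law $\mathbb P^-_{\la,\mu}$, let $\varepsilon$ be an independent Bernoulli variable with mean $z$, and put $X=\max\{\ell(\la),\ell(\mu),\ell(\kappa)+\varepsilon\}$. If $\ell(\la)\ne\ell(\mu)$, then the first column is fixed, and $X=\ell(\nu)$ for every possible $\nu$. If $\ell(\la)=\ell(\mu)=l$, then $X\in\{l,l+1\}$ and $\Prob\{X=l+1\}=zp^-\le p^+$. In both cases we can couple $(\kappa,\varepsilon)$ with a partition $\nu$ of law $\mathbb P^+_{\la,\mu}$ so that $\ell(\nu)\ge X$. Realize $\nu$ as a function of $\la,\mu,\kappa,\varepsilon$ and an independent uniform variable.

Start with empty partitions on the axes. Define $\la(m,n)$ as the value of this function, for $z=x_ny_m$, at $\la(m-1,n)$, $\la(m,n-1)$, $\la(m-1,n-1)$, $\varepsilon_{m,n}$ and a new uniform variable $U_{m,n}$. The right-hand side of \eqref{eq:lpp} is nondecreasing in the values of $G$, so $\ell(\la(m,n))\ge G(m,n)$ by induction.

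To see that this is a Macdonald field, use induction on the number of unit squares under a path. Let the new path be obtained from the old one by moving a corner from $(m-1,n-1)$ to $(m,n)$. Condition on the partitions at the common points. By \eqref{eq:skew}, they have the same law in the two Macdonald processes. The conditional law of $\la(m-1,n-1)$ is $\mathbb P^-$, and $(\varepsilon_{m,n},U_{m,n})$ is independent of the partitions on the old path. Hence the conditional law of $\la(m,n)$ is $\mathbb P^+$, as required.

It remains to prove the estimate, for any $(q,t)$. We have $G=\ell(\la^{t,t})$, and $\ell(\la^{q,t})-G$ has a constant sign. Therefore, at each point,
$$
\E|\ell(\la^{q,t})-G|=|\E\ell(\la^{q,t})-\E\ell(\la^{t,t})|.
$$
For $t>0$, apply Corollary \ref{cr:mean} to the spin $\frac12$ model, which does not depend on $q$. Both expectations on the right lie between $\E\dd$ and $\E\dd+c(\max(q,t),t)$. The case $t=0$ follows by continuity of the right-hand side.
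\end{proof}

For $q=0$, the main theorem of \cite{BBW} states the following. Along any down-right path, the lengths $\ell(\la(m,n))$ have the same joint law as the values $\dd(m,n)$ for the spin $\frac12$ model with the same $t$, $x_n$ and $y_m$. Here is its extension to all $q$.

\begin{theorem}\label{th:path}
Let $q\in[0,1)$, $t\in(0,1)$, and let $\Gamma$ be a down-right path. The Macdonald process on $\Gamma$ and the spin $\frac12$ model can be coupled so that for all $(m,n)\in\Gamma$,
$$
\E\bigl|\ell(\la(m,n))-\dd(m,n)\bigr|\le\begin{cases}c(q,t),&q\ge t,\\ 2c(t,t),&q<t.\end{cases}
$$
If $q\ge t$, then in addition $\ell(\la(m,n))\ge\dd(m,n)$ on all of $\Gamma$, almost surely.
\end{theorem}

\begin{proof}
By \cite{BBW}, we may realize the restriction of $\dd$ to $\Gamma$ as $\ell(\la^{0,t})$ in Theorem \ref{th:field}. If $q\ge t$, then $\dd\le G\le\ell(\la^{q,t})$ on $\Gamma$, and the estimate is Corollary \ref{cr:mean}. If $q<t$, then $\dd$ and $\ell(\la^{q,t})$ are both within $c(t,t)$ of $G$ in mean.
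\end{proof}

\begin{remark}
For $q>0$ the error cannot be removed. With $z=x_1y_1$, we have $\Prob\{\dd(1,1)=0\}=(1-z)/(1-tz)$, while $\Prob\{\ell(\la(1,1))=0\}=(z;q)_\infty/(tz;q)_\infty$ is strictly smaller.
\end{remark}

\begin{corollary}\label{cr:universal}
Let the variables $x_n,y_m$, the points $\mathbf a_1,\dots,\mathbf a_k$ on a down-right path, and real numbers $A_1,\dots,A_k,B$ depend arbitrarily on a parameter $L$, with $B\to\infty$ as $L\to\infty$. Fix $(q,t)\in[0,1)^2$. Then for the Macdonald process, the vector $\bigl((\ell(\la(\mathbf a_i))-A_i)/B\bigr)_{i\le k}$ converges in law if and only if $\bigl((G(\mathbf a_i)-A_i)/B\bigr)_{i\le k}$ does, and the limits coincide. In particular, the limit does not depend on $(q,t)$.
\end{corollary}

\begin{proof}
In the coupling of Theorem \ref{th:field}, the difference of the two vectors tends to $0$ in mean.
\end{proof}

\section{Airy asymptotics for homogeneous Macdonald processes}\label{sc:airy}

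In this section $x_n\equiv x$, $y_m\equiv y$, and $z=xy\in(0,1)$. The partitions $\la(L,1),\la(L,2),\dots$ form the ascending Macdonald process of \cite{BC} whose second specialization consists of $L$ variables equal to $y$. For $z<\theta<z^{-1}$ put
\begin{gather*}
D(\theta)=\theta-\frac{(\sqrt\theta-\sqrt z)^2}{1-z},\qquad
\sigma_\theta=\frac{(z\theta)^{1/6}\bigl(1-\sqrt{z/\theta}\bigr)^{2/3}\bigl(1-\sqrt{z\theta}\bigr)^{2/3}}{1-z},\\
\tau_\theta=\frac{2\sigma_\theta^2}{D'(\theta)(1-D'(\theta))}.
\end{gather*}

\begin{theorem}
For any $(q,t)\in[0,1)^2$ and $z<\theta<z^{-1}$, as $L\to\infty$,
$$
\frac{\ell\bigl(\la(L,\lfloor\theta L+\tau_\theta sL^{2/3}\rfloor)\bigr)-D(\theta)L-D'(\theta)\tau_\theta sL^{2/3}}{\sigma_\theta L^{1/3}}\ \longrightarrow\ \mathcal A_2(s)-s^2
$$
in the sense of finite-dimensional distributions in $s\in\mathbb R$, where $\mathcal A_2$ is the stationary Airy$_2$ process.
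\end{theorem}

\begin{proof}
Aggarwal, Corwin and Hegde \cite{ACH} proved that the height function of the colored spin $\frac12$ model converges to the Airy sheet, for every $t\in[0,1)$. Setting the first argument of the sheet to zero gives the displayed convergence with $\dd(L,\cdot)$ in place of $\ell(\la(L,\cdot))$. We only need the case $t=0$, where $\dd=G$. Any finitely many points $(L,n)$ lie on one down-right path, so Corollary \ref{cr:universal} completes the proof.
\end{proof}

\end{document}
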